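\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nn}{{\cal N}}
\newcommand{\hh}{{\cal H}}
\newcommand{\sss}{{\cal S}}
\newcommand{\aaa}{{\cal A}}
\newcommand{\bb}{{\cal B}}
\newcommand{\pp}{{\cal P}}
\newcommand{\gr}{{\cal G}}
\newcommand{\la}{\langle\,}
\newcommand{\ra}{\,\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cy}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\begin{document}

\title{A Boone--Higman embedding theorem\\ for totally orderable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated totally orderable group has solvable word
problem if and only if it embeds into a finitely presented totally orderable
group whose derived subgroup is simple. No finitely generated orderable group
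is simple, so this is the form that the Boone--Higman conjecture takes for
orderable groups. Every order of the given group extends to the larger one. In
particular, one such group contains all countable diagram groups. We also show
that a subgroup of a diagram group with no non-Abelian free subgroups embeds
into R.\,Thompson's group $F$, which solves a problem of Guba and Sapir.
\end{abstract}

\tableofcontents

\section{Introduction}

By an {\em order\/} on a group we mean a total order invariant under
multiplication on both sides. A group that has one is {\em orderable}. If
invariance is required only on the left, we speak of {\em left orders\/} and
{\em left-orderable\/} groups.

Guba and Sapir \cite{GS} proved that diagram groups are orderable. All
countable diagram groups lie in one finitely presented group $\gr_1$, and they
showed that $\gr_1$ is a semi-direct product of a partially commutative group
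and R.\,Thompson's group $F$, where $F$ preserves an order on the generators.
The group $F$ itself is finitely presented, is orderable, and has a simple
derived subgroup \cite{CFP}. One cannot ask for simplicity here, because a
nontrivial finitely generated orderable group maps onto $\Z$. However, $F$ has
no non-Abelian free subgroups, and every simple subgroup of a diagram group
embeds into $F$ \cite[Theorem 6.3]{GS}. Which groups, then, are subgroups of
groups that share these three properties of $F$? The word problem is an
obstruction, and our main result (Theorem \ref{main}) says that it is the only
one:
\begin{quote}\em
Every finitely generated orderable group $G$ with solvable word problem embeds
into a finitely presented group $E$ such that the derived subgroup of $E$ is
simple, all proper quotients of $E$ are cyclic, and every order on $G$ extends
to an order on $E$.
\end{quote}

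Boone and Higman \cite{BH} proved that a finitely generated group has solvable
word problem exactly when it embeds into a simple subgroup of a finitely
presented group. Their conjecture that the simple group can itself be finitely
presented was recently proved by OpenAI \cite{OAI}. The simple groups obtained
there contain Thompson's group $V$, so they are not even left-orderable. For
one-sided orders, Bludov and Glass \cite{BG09} obtained an analogue of the
Boone--Higman theorem, and Darbinyan and Steenbock \cite{DS} made the simple
subgroup finitely generated. Hyde and Lodha \cite{HL} found the first finitely
presented simple left-orderable groups. For two-sided orders, the closest
earlier work known to us is the construction by Bludov and Glass \cite{BG12} of
a finitely presented orderable group with unsolvable word problem.

The proof produces a finitely generated orderable group $W$ that contains the
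wreath power, in the sense of P.\,Hall \cite{Hall}, of $W\times G$. The group
$E$ is an ascending HNN extension of $W$. Two features of this scheme appear in
\cite{OAI}, for monoids and for Steinberg groups respectively. One is the use
of the recursion theorem, with long codes that make the self-referential calls
shorter than the input. The other is the use of an endomorphism to kill the
kernel of a finitely presented cover. No result of \cite{OAI} is used. The main
new difficulty is to simulate programs without destroying orders. We do this
with a semi-direct product of the kind used in \cite{GS}. An arbitrary finitely
presented group enters it only through the commutation graph, so its torsion
does no harm.

Sections \ref{orders} and \ref{ropes} contain general tools. Programs are
encoded in Section \ref{programs}, the group $W$ is built in Section
\ref{self}, and it is ordered in Section \ref{orderability}. Section
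\ref{embedding} contains the main theorem and its consequences. In Section
\ref{diagram}, which is independent of the rest, we solve
\cite[Problem 6.5]{GS} (see also \cite[Question 6.3]{Ge}).
\vspace{1ex}

Groups act on the left, and $[a,b]=aba^{-1}b^{-1}$. The derived subgroup of $G$
is $[G,G]$. Words may contain inverse letters and need not be reduced. We write
$|w|$ for the length of a word and $|g|$ for the word length of a group element.
For a graph $\Delta$, the {\em partially commutative group\/} $A(\Delta)$ is
generated by the vertices, with a commutation relation for each edge.

\section{Orders on groups and on cosets}
\label{orders}

The first lemma is the mechanism of \cite[Theorem 6.1]{GS}. We include a proof.

\begin{lm}
\label{raag}
Let an orderable group $\Gamma$ act on a graph $\Delta$, preserving a total
order on the vertices. Then $A(\Delta)\rtimes\Gamma$ is orderable.
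\end{lm}

\proof
The map $x\mapsto1+x$ embeds $A(\Delta)$ into the group of units of the ring of
integer power series in partially commuting variables \cite{DK}. Order the
monomials of each degree by comparing their lexicographically least spellings.
Call $g\ne1$ positive if, in the first nonzero homogeneous component of $g-1$,
the greatest monomial has a positive coefficient. This component is unchanged
by conjugation and changes sign under inversion. For a product of two positive
elements, it is the component of one of them or the sum of the two components.
So we have an order on $A(\Delta)$, and $\Gamma$ preserves it. Now order the
semi-direct product lexicographically.
\endproof

A subgroup $\Lambda\le K$ is {\em relatively convex\/} if the set $K/\Lambda$
has a total order invariant under $K$. The following facts are standard; see
\cite{ADS}.

\begin{lm}
\label{convex}
$1$. The preimage of a relatively convex subgroup under a homomorphism is
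relatively convex.

$2$. If $\Lambda$ is relatively convex in $M$ and $M$ is relatively convex in
$K$, then $\Lambda$ is relatively convex in $K$.

$3$. A retract of an orderable group is relatively convex.
\end{lm}

\proof
In part 1, one coset space embeds equivariantly into the other. In part 2,
compare cosets $k\Lambda$ first by $kM$, and inside $kM$ use the order
transported from $M/\Lambda$ by $k$. For part 3, let $\rho\colon K\to\Lambda$ be
a retraction. The action $k\cdot x=kx\rho(k)^{-1}$ of $K$ on itself preserves
any order on $K$, and the stabilizer of $1$ is $\Lambda$.
\endproof

\section{Rope groups}
\label{ropes}

The next construction is a permutation model of Higman's rope trick \cite{Hig}.
It uses functions that are constant on a half-line, as in B.\,H.\,Neumann's
embedding theorem for ordered groups \cite{Ne}.

Let $K$ be a group with a fixed finite generating set, let $\Lambda\le K$, and
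let $\Sigma$ be a $\Lambda$-set. We let $\Lambda$ act on $\Z\times\Sigma$ by
$$
l(n,x)=(n,lx)\quad\mbox{if }n<0,\qquad l(n,x)=(n,x)\quad\mbox{if }n\ge0 .
$$
The sets $\{n\}\times\Sigma$ are called {\em slices}. Let $\Omega$ be the induced
$K$-set. Its points are the pairs $[k,\xi]$ with $k\in K$ and
$\xi\in\Z\times\Sigma$, where $[kl,\xi]=[k,l\xi]$ for $l\in\Lambda$. It is a
disjoint union of {\em fibres}, one for each coset $k\Lambda$. A choice of the
representative $k$ identifies the fibre with $\Z\times\Sigma$.

Let $r$ send $[1,(n,x)]$ to $[1,(n+1,x)]$ and fix all other fibres pointwise.
The {\em rope group\/} $R(K,\Lambda,\Sigma)$ is the group of permutations of
$\Omega\sqcup K$ generated by $K$ and $r$. Here $K$ acts on itself by left
multiplication and $r$ fixes $K$ pointwise. Killing $r$ is thus a retraction
onto $K$.

For $l\in\Lambda$, put $l^\circ=[r,l]$. This element acts as $l$ on the slice
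$\{0\}\times\Sigma$ of the fibre $\Lambda$ and fixes everything else. In
particular, it commutes with $\Lambda$, and $lrl^{-1}=(l^\circ)^{-1}r$.

\begin{lm}
\label{rope}
Let $w$ be a word in $r$ and the generators of $K$ whose image in $K$ is
trivial, and let $k\in K$.

$1$. On the fibre $k\Lambda$, identified with $\Z\times\Sigma$ by means of $k$,
the word $w$ acts as a product $l_0r^{\pm1}l_1\cdots r^{\pm1}l_m$, where
$l_i\in\Lambda$, $\,l_0\cdots l_m=1$, and $\sum|l_i|\le|w|+2|k|$.

$2$. If $k\Lambda$ contains no element of length $\le|w|$, then this action is
trivial.

$3$. This action is a product of a power of $r$ and finitely many maps, each of
which acts on a single slice by an element of $\Lambda$. The product can be
computed if membership in $\Lambda$ is decidable.
\end{lm}

\proof
Spell $k$ by a shortest word, and apply the letters of $k^{-1}wk$ one at a time
to the fibre $\Lambda$. An occurrence of $r^{\pm1}$ has no effect unless the
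current image is the fibre $\Lambda$. Delete the occurrences that have no
effect. The remaining ones cut the word into pieces that take the fibre
$\Lambda$ to itself, so these pieces represent elements of $\Lambda$. This
proves part 1. If some occurrence remains, then a suffix of $w$ takes
$k\Lambda$ to $\Lambda$, which gives part 2. Finally, since $l_0\cdots l_m=1$,
the product in part 1 is a product of elements $lr^{\pm1}l^{-1}$ with
$l\in\Lambda$. Part 3 follows from the formula $lrl^{-1}=(l^\circ)^{-1}r$.
\endproof

\section{An orderable group that simulates all programs}
\label{programs}

Fix a standard numbering of programs whose inputs are reduced words in the
letters $y_1,y_2,\ldots$\,. For $e\ge1$, list without repetitions the words in
$y_1,\ldots,y_e$ accepted by program $e$. We can do this effectively so that at
each step $n\ge1$ at most one word is listed, and its length is at most $n$. Let
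$P_e$ be the group generated by $y_1,\ldots,y_e,z_1,z_2$ with the relator
\begin{equation}
\label{relator}
w\,z_1z_2^{100n+1}z_1z_2^{100n+2}\cdots z_1z_2^{100n+100}
\end{equation}
for every word $w$ listed at step $n$.

\begin{lm}
\label{dehn}
The word problem in $P_e$ is solvable uniformly in $e$. A word of length at most
$\ell$ that is trivial in $P_e$ can be transformed into the empty word, through
words of length at most $3\ell$, by deleting subwords $xx^{-1}$ and inserting
cyclic shifts of relators, or of their inverses, of length at most $2\ell$.
\end{lm}

\proof
A subword $(z_1z_2^jz_1)^{\pm1}$ determines the relator and the place where it
occurs. So a piece of (\ref{relator}) has length at most
$3(100n+100)+n+2\le603n$, while the relator has length more than $10^4n$. Thus
the presentation satisfies $C'(1/6)$. The relators of bounded length can be
found effectively, and both claims follow from Dehn's algorithm
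\cite[Chapter V]{LS}.
\endproof

We need two published embedding theorems.
\begin{itemize}
\item Every finitely generated group with solvable word problem embeds
quasi-isometrically into a finitely presented group with solvable word problem
(Olshanskii and Sapir \cite{OS}).
\item Every finitely presented group is a quotient, by a finitely generated
normal subgroup, of a hyperbolic group that has a finite index subgroup
embeddable into a partially commutative group. This is the version of the Rips
construction \cite{Rips} due to Haglund and Wise \cite[Section 10]{HW}.
\end{itemize}

\begin{lm}
\label{host}
There are groups $\Gamma_0$ and $Q$ with solvable word problems and an
epimorphism $\chi\colon\Gamma_0\to Q$ with the following properties. The group
$\Gamma_0$ is finitely presented and orderable, and the kernel of $\chi$ is
finitely generated. For all sufficiently large $e$, the group $Q$ contains
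$P_e$, the generators of $P_e$ can be computed from $e$, and
$$
|g|_{P_e}\le c\,|g|_Q/e\qquad(g\in P_e),
$$
where the constant $c$ does not depend on $e$.
\end{lm}

\proof
Let $B=\bigoplus_eP_e$. List its generators as $g_1,g_2,\ldots$, starting with
those of $P_1$, then those of $P_2$, and so on. The generators of $P_e$ then
have indices $\ge e$. In the free group $\Psi=\la x_1,x_2\ra$, the elements
$v_j=x_2^jx_1^{j!}x_2^{-j}$, $j\ge1$, freely generate a subgroup $\Psi_0$ with
decidable membership problem. Every occurrence of $v_j^{\pm1}$ in the reduced
form of $l\in\Psi_0$ contributes at least $j!$ to $|l|$.

Define $\pi\colon\Psi_0\to B$ by $\pi(v_j)=g_j$, let $\Psi_0$ act on $B$ by left
multiplication through $\pi$, and put $D=R(\Psi,\Psi_0,B)$. The group $D$ has
three generators, and its word problem is solvable by parts 2 and 3 of Lemma
\ref{rope}. The map $\pi(l)\mapsto l^\circ$ embeds $B$ into $D$.

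Suppose that a word of length $n$ represents $g\in P_e$ in $D$. It takes the
point $(0,1)$ of the fibre $\Psi_0$ to $(0,g)$. By part 1 of Lemma \ref{rope},
$g$ is a product of elements $\pi(l_i)$ with $\sum|l_i|\le n$. Projecting onto
$P_e$, we get $|g|_{P_e}\le n/e!$. Also, $g_j=[r,v_j]$ dies in every quotient of
$D$ of order at most $j$. Hence a given finite index subgroup of $D$ contains
$P_e$ for all large $e$.

Embed $D$ quasi-isometrically into a finitely presented group $Q_0$ with
solvable word problem, and apply the Haglund--Wise construction to $Q_0$. Let
$\Gamma_0$ be the finite index subgroup that embeds into a partially commutative
group. It is finitely presented, has solvable word problem, and is orderable by
Lemma \ref{raag}. Its image $Q$ has finite index in $Q_0$. The kernel of
$\Gamma_0\to Q$ has finite index in a finitely generated group. The remaining
claims follow from the previous paragraph.
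\endproof

Let $\tau,\sigma$ be a basis of $\Z^2$. For $g\in P_e*\Z^2$, let $\|g\|$ be the
sum of the lengths of the $P_e$-syllables in the normal form of $g$.

\begin{prop}
\label{machine}
There are a finitely presented orderable group $K$ with solvable word problem,
commuting elements $t,s\in K$, and a number $e_0$ such that the following holds.
For each $e\ge e_0$ there are a relatively convex subgroup $\Lambda_e\le K$
containing $t$ and $s$, an element $\hat y\in\Lambda_e$ for every generator $y$
of $P_e$, and a homomorphism $\chi\colon\Lambda_e\to P_e*\Z^2$ with
$\chi(\hat y)=y$, $\chi(t)=\tau$, $\chi(s)=\sigma$, such that
\begin{description}
\item[K1] $\|\chi(l)\|\le|l|_K/1000$ for all $l\in\Lambda_e$;
\item[K2] if a word $u$ is trivial in $P_e$, and $\hat u$ is the same word in
the elements $\hat y$, then $\hat ut\hat u^{-1}$ commutes with $s$;
\item[K3] membership in $\Lambda_e$ is decidable and $\chi$ is computable,
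uniformly in $e$.
\end{description}
\end{prop}

\proof
Take $\chi\colon\Gamma_0\to Q$ from Lemma \ref{host}. Let $\Phi$ be a free group
with basis $b_1,\ldots,b_m$, $m\ge2$, and let $\alpha\colon\Phi\to\Gamma_0$ be a
homomorphism whose image is the kernel of $\chi$. Let $\Delta$ be the graph with
vertices $t_u$ and $s_u$, $u\in\Gamma_0$, whose edges are the pairs
$\{t_u,s_v\}$ with $\chi(u)=\chi(v)$. The group $\Gamma=\Gamma_0\times\Phi$ acts
on $\Delta$ by
$$
(\gamma,w)\,t_u=t_{\gamma u\alpha(w)^{-1}},\qquad
(\gamma,w)\,s_u=s_{\gamma u}.
$$
Put $K=A(\Delta)\rtimes\Gamma$, $t=t_1$, $s=s_1$. Order each of the two families
of vertices as $\Gamma_0$ is ordered, and put the first family before the
second. The action preserves this order, so $K$ is orderable by Lemma
\ref{raag}. Equality and adjacency of vertices are decidable, so $K$ has
solvable word problem.

There are two orbits of vertices and one orbit of edges. The stabilizers of $t$
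and $s$ are $\{(\alpha(w),w)\mid w\in\Phi\}$ and $1\times\Phi$. Hence $K$ is
presented over $\Gamma$ by the generators $t,s$ and the finitely many relations
$$
[t,(\alpha(b_i),b_i)]=[s,(1,b_i)]=[t,s]=1 .
$$
It follows that $\chi$ extends to a homomorphism $K\to Q*\Z^2$ that kills $\Phi$
and takes $t,s$ to $\tau,\sigma$.

Now let $e$ be large. Let $\Phi_e\le\Phi$ be freely generated by the elements
$b_2^ib_1b_2^{-i}$, $1\le i\le e+2$. Compute a homomorphism
$\theta\colon\Phi_e\to\Gamma_0$ such that $\chi\theta$ takes this basis to the
generators of $P_e$. Let $L_e=\{(\theta(w),w)\mid w\in\Phi_e\}\le\Gamma$, and let
the elements $\hat y$ be the corresponding basis of $L_e$. Let $A_e$ be generated
by all $t_u$ and $s_u$ with $\chi(u)\in P_e$. The group $L_e$ preserves this set
of vertices. We put $\Lambda_e=A_e\rtimes L_e$.

To see that $\Lambda_e$ is relatively convex, apply Lemma \ref{convex}
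repeatedly. The subgroup $\Phi_e$ is a retract of the kernel of the exponent sum
$\Phi\to\Z$ of $b_2$. So $\Phi_e$ is relatively convex in $\Phi$, and
$\Gamma_0\times\Phi_e$ is relatively convex in $\Gamma$. The subgroup $L_e$ is a
retract of $\Gamma_0\times\Phi_e$. Therefore $A(\Delta)\rtimes L_e$ is relatively
convex in $K$. Killing the vertices outside $A_e$ retracts this group onto
$\Lambda_e$.

Clearly $\chi(\Lambda_e)\le P_e*\Z^2$. The total $Q$-length of the $Q$-syllables
of $\chi(l)$ is at most a fixed multiple of $|l|_K$. So Lemma \ref{host} gives
K1 for all large $e$. If $u$ is trivial in $P_e$, then
$\hat ut\hat u^{-1}=t_v$ with $\chi(v)=1$, and K2 follows. By the length estimate
of Lemma \ref{host}, membership in $P_e\le Q$ is decidable uniformly in $e$. An
element of $A(\Delta)$ lies in $A_e$ exactly when all letters of a reduced word
for it do. Membership in $L_e$ is decidable as well, and K3 follows.
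\endproof

\section{A group that contains its own wreath power}
\label{self}

For a group $V$, take copies $V_i$, $i\in\Z$, and define restricted regular
wreath products
$$
V_{[i,i]}=V_i,\qquad V_{[i,j]}=V_{[i,j-1]}\wr V_j ,
$$
where $V_j$ is the top group. They form a directed system in which each $V_i$ is
identified with itself. The union is Hall's wreath power \cite{Hall}. Let $V^*$
be its semi-direct product with the infinite cyclic group $\la d\ra$, where $d$
shifts $V_i$ to $V_{i+1}$. We identify $V$ with $V_0$, so that $V^*$ is generated
by $V$ and $d$.

For a quotient $A$ of $P_e$, let $P_e*\Z^2$ act on $\Sigma_A=\Z^2\times A$ as
follows. The elements $\tau$ and $\sigma$ increase the first and the second
coordinate by $1$. A generator $y$ of $P_e$ sends $(i,j,x)$ to $(i,j,yx)$ if
$i<0$ and $j<0$, and fixes the other points. Through $\chi$, this makes
$\Sigma_A$ a $\Lambda_e$-set. Put
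$$
R_A=R(K,\Lambda_e,\Sigma_A).
$$
We write points of the fibres as $[k,p,x]$, where $x\in A$ and the first
coordinate of $p\in\Z^3$ is the number of the slice. The action commutes with
right multiplication of $x$ by elements of $A$. The group $R_A$ is a quotient of
$R_{P_e}$, and it maps onto the group $R_1$ that corresponds to the trivial
quotient. All these groups are generated by the set $X$ consisting of $r$ and
the generators of $K$. Note that $X$ does not depend on $e$.

Suppose that a word $w$ over $X$ is trivial in $K$, and that, as an element of
$R_{P_e}$, it takes $[k,p,1]$ to $[k,p,\lambda]$. We then write
$\lambda=\lambda(w,k,p)$. By Lemma \ref{rope} and K1,
\begin{equation}
\label{short}
|\lambda(w,k,p)|\le(|w|+2|k|)/1000 .
\end{equation}
If $w$ is trivial in $R_1$, then $\lambda(w,k,p)$ is defined for all $k$ and $p$,
and it is multiplicative in $w$.

From now on, $G$ is a group with a finite generating set $Z$ and solvable word
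problem. Put $Y=X\sqcup Z\sqcup\{d\}$. We may assume that $e_0\ge|Y|$, and we
identify $Y$ with $\{y_1,\ldots,y_{|Y|}\}$. For a word $u$ in the generators of
$P_e$, let $\bar u$ be the result of erasing all letters that are not in $Y$.

\begin{thm}
\label{fixed}
There are a number $e\ge e_0$ and a group $W$ generated by $X$ with the
following properties. The group $H=(W\times G)^*$, generated by $Y$, is the
quotient of $P_e$ by the normal closure of the generators that are not in $Y$.
The identity map of $X$ extends to an isomorphism $W\cong R_H$.
\end{thm}

We will define the set of trivial words of $W$ by recursion on length, and only
afterwards check that it comes from a group. This requires a local notion. Call
a set $\nn$ of words {\em $n$-closed\/} if it contains the empty word and all
words $xx^{-1}$, where $x$ is a letter, and if the following conditions hold
whenever $|u|+|v|\le n$:
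\begin{description}
\item[C1] if $uv\in\nn$, then $vu\in\nn$;
\item[C2] if $u\in\nn$, then $v\in\nn$ if and only if $uv\in\nn$.
\end{description}
Among words of length at most $n$, membership in such a set is not affected by
inserting or deleting a member of $\nn$ at any place. In particular, if
$u\in\nn$ and $2|u|\le n$, then $u^{-1}\in\nn$. So a set that is $n$-closed for
all $n$ is the set of trivial words of a group.

Let $\aaa$ and $\bb$ be sets of words over disjoint alphabets, each containing
the empty word. Consider a word $w$ in the union of the alphabets. Two positions
of $w$ occupied by $\aaa$-letters are {\em linked\/} if the $\bb$-letters between
them form a word in $\bb$. Every position is linked to itself. We put $w$ in
$\aaa\wr\bb$ if all its $\bb$-letters together form a word in $\bb$ and, for
every $\aaa$-position, the letters at the positions linked to it form a word in
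$\aaa$. For sets of trivial words, this is the usual solution of the word
problem in a wreath product.

Given $\nn$, we use this operation to define sets $\nn_{[i,j]}$ as we defined
$V_{[i,j]}$. Membership of a word does not change when the interval $[i,j]$ is
enlarged. Define a set $\nn^*$ of words in the letters of $\nn$ and $d$ as
follows. Give each letter other than $d^{\pm1}$ a subscript, namely the exponent
sum of $d$ in the prefix before it. The word belongs to $\nn^*$ if its exponent
sum of $d$ is zero and the subscripted word lies in some $\nn_{[i,j]}$. If $\nn$
is the set of trivial words of $V$, then $\nn^*$ is the set of trivial words of
$V^*$. In any case, membership of a word of length $m$ in $\nn^*$ is computed
from the words of length at most $m$ in $\nn$.

\begin{lm}
\label{closed}
If $\aaa$ and $\bb$ are $n$-closed, then so is $\aaa\wr\bb$. If $\nn$ is
$n$-closed, then so is $\nn^*$.
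\end{lm}

\proof
The empty word and the words $xx^{-1}$ clearly belong to $\aaa\wr\bb$. If $|uv|\le
n$ and two of the words $u$, $v$, $uv$ lie in $\bb$, then so does the third. Hence
linking is an equivalence relation in every word of length at most $n$. Suppose
that the $\bb$-letters of such a word form a word in $\bb$. By the same remark,
a cyclic shift does not change the linking relation. It only shifts the word of
each class cyclically. This gives C1.

For C2, let $u\in\aaa\wr\bb$. The conditions on the $\bb$-letters of $v$ and of
$uv$ are equivalent. Every class of $uv$ is a class of $u$ followed by a class of
$v$, where one of the two may be absent, and every class of $v$ occurs in this
way. So C2 follows from C2 for $\aaa$.

By induction, all sets $\nn_{[i,j]}$ are $n$-closed. If the exponent sum of $d$ in
a word is zero, then a cyclic shift changes all subscripts by the same amount.
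Prefixing a word with zero exponent sum changes no subscripts. So $\nn^*$ is
$n$-closed.
\endproof

\proof[Proof of Theorem \ref{fixed}]
For each $e\ge e_0$ we define three sets simultaneously: a set $\nn$ of words
over $X$, a set $\hh$ of words over $Y$, and a subset $\sss\subseteq P_e$.
\begin{itemize}
\item $\hh=(\nn\times G)^*$. Here $\nn\times G$ consists of the words over
$X\sqcup Z$ whose $X$-letters form a word in $\nn$ and whose $Z$-letters form a
word that is trivial in $G$.
\item $a\in\sss$ if $\bar u\in\hh$, where $u$ is the lexicographically least
shortest word for $a$.
\item $\nn$ contains the empty word. A nonempty word $w$ belongs to $\nn$ if it
is trivial in $R_1$ and $\lambda(w,k,p)\in\sss$ for all $p\in\Z^3$ and all $k\in
K$ with $|k|\le|w|$.
\end{itemize}
By (\ref{short}), the last clause refers only to words of $\nn$ that are shorter
than $w$. So this is a valid recursive definition.

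It is also effective. By Lemma \ref{rope} and K3, we can decide whether $w$ is
trivial in $R_1$. If it is, then for each $k$ the function
$p\mapsto\lambda(w,k,p)$ is trivial outside finitely many slices. On each of these
it is an explicit product of functions that are constant on a quadrant and
trivial off it. So we can list its finitely many values. Thus membership in
$\hh$ is decidable uniformly in $e$, whatever program $e$ does.

By the recursion theorem, which provides arbitrarily large fixed points
\cite[Chapter 11]{Ro}, there is $e\ge e_0$ such that program $e$ accepts exactly
the reduced words of the corresponding set $\hh$. Fix this $e$ and write
$\Lambda=\Lambda_e$.

We prove by induction that $\nn$ is $n$-closed for all $n$. It contains the empty
word and the words $xx^{-1}$, so it is $0$-closed. Suppose that it is
$(n-1)$-closed. Then $\nn\times G$ is $(n-1)$-closed, and so is $\hh$ by Lemma
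\ref{closed}.
\vspace{1ex}

{\em Step 1.} Put $\ell=n/25$. We claim that if words $u,v$ of length at most
$\ell$ are equal in $P_e$, then $\bar u\in\hh$ if and only if $\bar v\in\hh$.

Apply Lemma \ref{dehn} to $u^{-1}v$ and erase the letters outside $Y$. This
transforms $\bar u^{-1}\bar v$ into the empty word through words of length at most
$6\ell$. The moves are deletions of $xx^{-1}$ and insertions of cyclic shifts of
words $w^{\pm1}$, where $w$ is accepted by program $e$ and $|w|\le4\ell$. These
words $w$ lie in $\hh$ by the choice of $e$. Since $8\ell<n$, it follows that
$\bar u^{-1}\bar v\in\hh$. Therefore $\bar u$, $\,\bar u\bar u^{-1}\bar v$ and
$\bar v$ lie in $\hh$ simultaneously, as claimed.

Thus any word of length at most $\ell$ for an element can be used to test its
membership in $\sss$. So, for $a,b\in P_e$ of length at most $n/50$,
\begin{equation}
\label{local}
ab\in\sss\iff ba\in\sss,\qquad\mbox{and}\qquad
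a\in\sss\ \Longrightarrow\ (\,b\in\sss\iff ab\in\sss\,).
\end{equation}

{\em Step 2.} Let $|w|\le n$, and let $w$ be trivial in $R_1$. Call $k\in K$ {\em
good\/} for $w$ if $\lambda(w,k,p)\in\sss$ for all $p$. Suppose that
$k\Lambda=k'\Lambda$ and $|k|,|k'|\le2n$. Then $[k',p,1]=[k,p_1,b]$, where
$p\mapsto p_1$ is a bijection and $|b|\le4n/1000$ by K1. Hence
$$
\lambda(w,k',p)=b^{-1}\lambda(w,k,p_1)\,b .
$$
By (\ref{short}) and (\ref{local}), $k$ is good if and only if $k'$ is good. A
fibre with no representative of length $\le|w|$ is fixed pointwise by $w$.
Therefore $w\in\nn$ if and only if all $k$ with $|k|\le2n$ are good for $w$.
\vspace{1ex}

{\em Step 3.} Condition C2 follows from Step 2, from (\ref{local}), and from the
equality $\lambda(uv,k,p)=\lambda(u,k,p)\lambda(v,k,p)$.

It suffices to check C1 for a shift by one letter $x$. Let $w\in\nn$ with $|w|\le
n$, and let the shifted word $w'$ be equal to $xwx^{-1}$ in $R_{P_e}$. Then $w'$
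is trivial in $R_1$. Let $|k|\le n$. If $x\in K$, then
$\lambda(w',k,p)=\lambda(w,x^{-1}k,p)$, so $k$ is good for $w'$ by Step 2. Now let
$x=r^{\pm1}$. If $k\notin\Lambda$, then $\lambda(w',k,p)=\lambda(w,k,p)$. If
$k\in\Lambda$, then by Step 2 we may take $k=1$, and the functions
$\lambda(w',1,\cdot)$ and $\lambda(w,1,\cdot)$ differ by a shift of the slices. In
all cases $k$ is good for $w'$, so $w'\in\nn$. The induction is complete.
\vspace{1ex}

Thus $\nn$ is the set of trivial words of a group $W$, and $\hh$ is the set of
trivial words of $H=(W\times G)^*$. Program $e$ accepts exactly the reduced
trivial words of $H$. By (\ref{relator}), killing the generators of $P_e$ outside
$Y$ gives $H$, and $\sss$ is the kernel of $P_e\to H$. By the definition of $\nn$
and part 2 of Lemma \ref{rope}, a word lies in $\nn$ exactly when it is trivial
in $R_H$.
\endproof

We keep $e$, $W=R_H$ and $H$ fixed, and put $V=W\times G$. For a generator $y$ of
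$P_e$, define the following words over $X$:
$$
y^\circ=[r,\hat y],\qquad y'=[t^\circ,y^\circ],\qquad y''=[s^\circ,y'] .
$$
In $W$, these elements act only on the slice $0$ of the fibre $\Lambda$. There
they multiply the $H$-coordinate by $y$ on the quadrant $\{i<0,\,j<0\}$, on the
ray $\{i=0,\,j<0\}$, and at the point $(0,0)$, respectively. So $y\mapsto y''$
defines an embedding $\iota\colon H\to[W,W]$. Let
$$
f\colon W\to W
$$
be the restriction of $\iota$ to the subgroup $W\le V\le H$.

\begin{lm}
\label{cover}
There are a finitely presented group $U$ and an epimorphism $U\to W$ such that
$\iota$ lifts to a homomorphism $H\to U$.
\end{lm}

\proof
Let $U$ be generated by $X$, subject to the relations of $K$ and the following
finitely many relations, all of which hold in $W$:
\begin{itemize}
\item $x^\circ=[r,x]$ commutes with $\tilde x$, for all $x,\tilde x$ among $t$,
$s$ and the elements $\hat y$;
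\item $[y^\circ,\tilde y']=[y',\tilde y'']=1$ for all generators $y,\tilde y$ of
$P_e$;
\item $y''=1$ for all generators $y$ of $P_e$ that are not in $Y$.
\end{itemize}
For a word $u$ in the generators of $P_e$, let $u^\circ$, $u'$, $u''$ be the same
word in the elements $y^\circ$, $y'$, $y''$. It suffices to show that $u''=1$ in
$U$ whenever $u=1$ in $P_e$.

We have $rxr^{-1}=x^\circ x$. So, by the first family of relations, every relation
between $t$, $s$ and the elements $\hat y$ also holds between $t^\circ$,
$s^\circ$ and the elements $y^\circ$. By K2, the element $s^\circ$ commutes with
both $t^\circ$ and $u^\circ t^\circ(u^\circ)^{-1}$. The second family gives
$$
t^\circ u^\circ(t^\circ)^{-1}=u'u^\circ,\qquad
s^\circ u'(s^\circ)^{-1}=u''u' .
$$
The first equality says that $u^\circ t^\circ(u^\circ)^{-1}=(u')^{-1}t^\circ$.
Hence $s^\circ$ commutes with $u'$, and the second equality gives $u''=1$.
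\endproof

\section{Orderability}
\label{orderability}

By Proposition \ref{machine}, we can fix an order on $K$ and a $K$-invariant
total order on the set $K/\Lambda$ of fibres. The lexicographic order on $\Z^3$
is preserved by $r$ and by $\Lambda$, since $\Lambda$ translates each slice.

\begin{lm}
\label{left}
If $G$ is left-orderable, then so is $W$.
\end{lm}

\proof
The group $R_1$ acts faithfully by order-preserving maps on a totally ordered
set, so it is left-orderable. By the Burns--Hale theorem \cite{BuHa}, it suffices
to show that every nontrivial finitely generated subgroup $J\le W$ has a
nontrivial left-orderable quotient. We use induction on the least $n$ such that
$J$ is generated by elements of length at most $n$.

We may assume that $J$ has trivial image in $R_1$. Then each pair $k,p$ gives a
homomorphism $J\to H$, and one of them with $|k|\le n$ is nontrivial. By
(\ref{short}), its image $J_1$ is generated by words of length less than $n$. We
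may assume that the exponent sum of $d$ vanishes on $J_1$, so that $J_1$ lies in
some $V_{[i,j]}$.

Either $J_1$ maps nontrivially to $V_j$, or it lies in the base group and maps
nontrivially to one of the coordinates $V_{[i,j-1]}$. In both cases, the images
of the generators are represented by subsequences of their words. Repeating this
step, we obtain a nontrivial quotient of $J$ in $W\times G$ that is generated by
words of length less than $n$. It projects nontrivially to $G$ or to $W$. In the
first case we are done, and in the second the inductive assumption applies.
\endproof

\begin{lm}
\label{order}
For every order on $G$ there is an order on $W$ that is preserved by $f$ and for
which $\iota\colon G\to W$ is increasing.
\end{lm}

\proof
By Lemma \ref{left}, we can fix a left order on $V$. A {\em cone\/} in a group is
a subsemigroup, possibly empty, that is closed under conjugation and does not
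contain $1$. From a cone $C$ in $W$ we construct cones $C_V$ in $V$, $C_H$ in $H$,
and $C^+$ in $W$.

Let $C_V$ consist of the pairs $(w,g)$ such that $g>1$, or $g=1$ and $w\in C$.

Define cones in the groups $V_{[i,j]}$ by induction, starting from $C_V$. An
element belongs to the cone if its image in $V_j$ lies in $C_V$. It also belongs
to the cone if this image is trivial and its value at the greatest point of its
support lies in the cone of $V_{[i,j-1]}$. Here the support is compared by the
fixed left order on $V_j$. These cones agree with the inclusions and with the
shift. Let $C_H$ be their union together with all elements that have a positive
exponent sum of $d$.

To define $C^+$, we assign a {\em leading term\/} to each element $g\ne1$ of
$W=R_H$. If the image of $g$ in $K$ is nontrivial, it is the leading term.
Otherwise $g$ acts nontrivially on finitely many fibres by Lemma \ref{rope}. Take
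the greatest of them and identify it with $\Z^3\times H$. Part 3 of Lemma
\ref{rope} leaves three cases.
\begin{enumerate}
\item The element $g$ shifts the slices by a nonzero integer. This integer is the
leading term.
\item Otherwise $g$ acts nontrivially on finitely many slices. If it translates
the $\Z^2$-coordinate of the highest of them by a nonzero vector, this vector is
the leading term.
\item Otherwise, on that slice, $g$ multiplies the $H$-coordinate at $(i,j)$ by
an element $h(i,j)$. Both $i$ and $j$ are bounded above on the support of $h$, so
the support has a lexicographically greatest point. The value of $h$ at this
point is the leading term.
\end{enumerate}
We put $g\in C^+$ if its leading term is positive in $K$, $\Z$ or $\Z^2$, or
belongs to $C_H$.

Changing the representative of the fibre, or conjugating $g$, replaces the
leading term by a conjugate. Indeed, $K$ preserves the order of the fibres, while
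$r$ and $\Lambda$ preserve the order of $\Z^3$, translate the slices, and act on
the $H$-coordinate by left multiplication. If two elements of $C^+$ have their
leading terms at different places of this lexicographic search, then the one
found first is the leading term of the product. If they are at the same place,
then their product is nontrivial, and it is the leading term of the product.
Hence $C^+$ is a cone.

The operation $C\mapsto C^+$ is monotone and commutes with increasing unions. Put
$C_0=\emptyset$, $C_{m+1}=C_m^+$ and $C=\bigcup C_m$. Then $C$ is a cone and
$C^+=C$.

We show by induction on $|g|$ that every $g\ne1$ lies in $C\cup C^{-1}$. This is
clear unless the leading term of $g$ is an element $h\in H$. In that case, choose
a representative of the fibre of length at most $|g|$. By (\ref{short}), $|h|<|g|$.
If the exponent sum of $d$ in $h$ is nonzero, we are done. Otherwise, the
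definition of $C_H$ leads from $h$ to a nontrivial element $v\in V$, represented by
a subsequence of a shortest word for $h$, such that $h^{\pm1}\in C_H$ if and only
if $v^{\pm1}\in C_V$. Either $v$ has a nontrivial $G$-coordinate, or $v\in W$ and
$|v|<|g|$. In both cases $v\in C_V\cup C_V^{-1}$, as required.

So $C$ is the positive cone of an order on $W$. The leading term of $\iota(h)$ is
$h$, and $C_H\cap V=C_V$. Therefore $f(C)\subseteq C$, and $\iota$ takes the
positive elements of $G$ into $C$.
\endproof

\section{The embedding theorem}
\label{embedding}

\begin{thm}
\label{main}
Let $G$ be a finitely generated orderable group with solvable word problem. Then
there is a finitely presented group $E$ such that

$1$. $[E,E]$ is a simple group containing $G$, and $E/[E,E]\cong\Z$;

$2$. every nontrivial normal subgroup of $E$ contains $[E,E]$;

$3$. every order on $G$ extends to an order on $E$.
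\end{thm}

\proof
Let $E$ be the ascending HNN extension
$$
E=\la W,c\mid cwc^{-1}=f(w),\ w\in W\ra .
$$
By Lemma \ref{cover}, the composition $U\to W\stackrel{f}{\to}W$ lifts to an
endomorphism $\tilde f$ of $U$ that kills the kernel of $U\to W$. Consider the
finitely presented group
$$
\la U,c\mid cxc^{-1}=\tilde f(x),\ x\in X\ra .
$$
In this group $cuc^{-1}=\tilde f(u)$ for all $u\in U$, so the kernel of $U\to W$
becomes trivial. Hence this group is $E$.

The subgroups $W_m=c^{-m}Wc^m$ increase with $m$. Their union $S$ is normal,
$E/S\cong\Z$, and $S$ contains the copy $\iota(G)$ of $G$. We have
$f(W)\le[W,W]$, and $[W,W]\ne W$ because $W$ maps onto the free group $\Phi$.
So the subgroups $W_m$ are all distinct.

Let $g\in W$, $g\ne1$. In $H$, the subgroups $V_{-1}$ and $gV_{-1}g^{-1}$ commute.
Hence $[[u,g],v]=[u,v]$ for all $u,v\in V_{-1}$. So the normal closure of $g$ in
$H$ contains $[V_{-1},V_{-1}]$ and its conjugate $[V_0,V_0]$. Applying $\iota$, we
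see that the normal closure of $f(g)$ in $W$ contains $f([W,W])$, and therefore
contains $f^2(W)$. In other words, the normal closure in $W_{m+1}$ of any
nontrivial element of $W_m$ contains $W_{m-1}$. Every element of $S$ lies in $W_m$
for all large $m$, so $S$ is simple. It is non-Abelian, so $S=[E,E]$. This proves
part 1.

A normal subgroup that does not contain $S$ meets $S$ trivially and centralizes
it. A nontrivial element of such a subgroup has the form $gc^k$ with $g\in W_m$
and $k\ne0$. It normalizes $W_m$, which gives $W_{m-k}=W_m$. This contradiction
proves part 2.

Finally, take the order on $W$ from Lemma \ref{order}. Since $f$ preserves it, it
extends to an order on $S$ that is invariant under conjugation by $c$. Ordering
$E=S\rtimes\la c\ra$ lexicographically, we obtain part 3.
\endproof

\begin{cy}
\label{iff}
A finitely generated orderable group has solvable word problem if and only if it
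embeds into a finitely presented orderable group with simple derived subgroup.
\end{cy}

\proof
One direction is Theorem \ref{main}. The other is Kuznetsov's argument. Let $E$
be finitely presented with $[E,E]$ simple, and fix $a\in[E,E]$, $a\ne1$. A word
$w$ is nontrivial in $E$ if and only if it is nontrivial in $E/[E,E]$ or $a$ lies
in its normal closure. So both the trivial and the nontrivial words are
recursively enumerable.
\endproof

The group $\gr_1$ is finitely generated, has solvable word problem and contains
all countable diagram groups \cite{GS2}. It is orderable by \cite{GS}. This gives
the following strengthening of the main theorem of \cite{GS}.

\begin{cy}
There is a finitely presented orderable group whose derived subgroup is simple
and contains every countable diagram group.
\end{cy}

Darbinyan \cite{Da} constructed a two-generated orderable group with solvable
word problem that does not embed into any group with a computable left order.
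Applying Theorem \ref{main} to it, we get another corollary.

\begin{cy}
There is a finitely presented orderable group with simple derived subgroup, and
hence with solvable word problem, that has no computable left order.
\end{cy}

The order on $G$ was not used in the construction of $E$. If $G$ is only
left-orderable, then $E$ is left-orderable by Lemma \ref{left}. For one-sided
orders the infinite cyclic quotient is no longer forced, but our method does not
remove it.

\begin{prob}
Does every finitely generated left-orderable group with solvable word problem
embed into a finitely presented simple left-orderable group?
\end{prob}

\begin{prob}
Can the group $E$ in Theorem \ref{main} be chosen of type $F_\infty$, as Thompson's
group $F$ is?
\end{prob}

\section{Diagram groups without free subgroups}
\label{diagram}

Guba and Sapir showed that a subgroup of a diagram group with no non-Abelian free
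subgroups is an extension of a free Abelian group by a subgroup of $F$
\cite[Theorem 6.6]{GS}. They asked whether it embeds into $F$. It does.

\begin{thm}
\label{embF}
Every subgroup of a diagram group either contains a non-Abelian free subgroup or
embeds into $F$.
\end{thm}

We recall two facts. First, every diagram group embeds into an orderable group
$A\rtimes F$, where $A$ is partially commutative; see Theorems 3.3, 5.6, 6.1 and
the proof of Theorem 6.2 in \cite{GS}. The generators of $A$ are pairs $(h,i)$.
Here $h$ runs over a set of increasing embeddings of $[0,1]$ into itself, and $i$
runs over an index set. Two distinct generators commute exactly when the images
of their maps have disjoint interiors. An element $\phi\in F$ sends $(h,i)$ to
$(\phi h,i)$.

Second, we need the centralizer theorem of Servatius \cite{Se}. The {\em
support\/} $S(a)$ of $a\in A$ is the set of generators occurring in a cyclically
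reduced conjugate of $a$. Call $a\ne1$ {\em pure\/} if it is not a proper power
and $S(a)$ cannot be split into two nonempty commuting subsets. Every $a\ne1$ has
a decomposition
$$
a=x\,q_1^{m_1}\cdots q_k^{m_k}x^{-1},\qquad m_i\ne0,
$$
where the $q_i$ are cyclically reduced pure elements with disjoint commuting
supports. The centralizer of $a$ is
$x(\la q_1\ra\times\cdots\times\la q_k\ra\times L)x^{-1}$, where $L$ is generated
by the generators outside $S(a)$ that commute with $S(a)$. We call the elements
$xq_i^{\pm1}x^{-1}$ {\em pure factors\/} of $a$.

\proof[Proof of Theorem \ref{embF}]
Let $G\le A\rtimes F$ have no non-Abelian free subgroups. Denote by $\bar g$ the
image of $g\in G$ in $F$, and by $\bar G$ the image of $G$. The subgroup $N=G\cap
A$ is Abelian by \cite[Lemma 6.7]{GS}. Let $\pp$ be the set of positive pure
factors of nontrivial elements of $N$. The group $G$ acts on $\pp$ by
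conjugation, and we write $gp$ for this action.

An element of $A$ that commutes with $a$ commutes with the pure factors of $a$.
Hence the elements of $\pp$ commute pairwise. By the centralizer theorem,
distinct elements of $\pp$ have disjoint commuting supports. Let $J(p)$ be the
union of the interiors of the images of the maps $h$ with $(h,i)\in S(p)$. These
nonempty open sets are pairwise disjoint, and $J(gp)=\bar gJ(p)$. If $\bar g$
preserves $J(p)$, then $gp=p$, so $\bar g$ permutes the finite set $S(p)$. Then a
power of $\bar g$ is the identity on $J(p)$. As $\bar g$ is increasing, it is
itself the identity on $J(p)$.

Choose a point $p_0$ in each $G$-orbit of $\pp$. For $p$ in this orbit, choose
$\phi_p\in\bar G$ taking $J(p_0)$ to $J(p)$. By the previous paragraph, its
restriction to $J(p_0)$ does not depend on the choice. Let
$\rho_p\colon A\to\la S(p_0)\ra$ be the retraction onto $\la S(p)\ra$ followed by
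$\phi_p^{-1}$. Then $\rho_{gp}(\bar ga\bar g^{-1})=\rho_p(a)$ for all $a\in A$ and
$g\in G$. Put $e_p=\rho_p(p)$. If $g=a\bar g$ with $a\in A$, then
$$
e_{gp}=\rho_{gp}(a)\,e_p\,\rho_{gp}(a)^{-1}.
$$
So each $e_p$ is conjugate to $e_{p_0}$ in $\la S(p_0)\ra$. The centralizer of
$e_{p_0}$ in this group is $\la e_{p_0}\ra$. For every conjugate $e$ of $e_{p_0}$,
choose $z(e)\in\la S(p_0)\ra$ with $e=z(e)e_{p_0}z(e)^{-1}$. Define integers
$\kappa(g,p)$ by
$$
z(e_{gp})^{-1}\rho_{gp}(a)\,z(e_p)=e_{p_0}^{\kappa(g,p)} .
$$
They satisfy $\kappa(g'g,p)=\kappa(g',gp)+\kappa(g,p)$.

Since the supports are disjoint, $\rho_{gp}(a)=1$ for all but finitely many $p$.
For such $p$ we have $e_{gp}=e_p$, and so $\kappa(g,p)=0$. If $g\in N$, then
$\kappa(g,p)$ is the exponent of $p$ in the decomposition of $g$, because $\rho_p$
kills all other elements of $\pp$.

For each $p_0$, choose a nontrivial element $b_{p_0}\in F$ supported in $J(p_0)$,
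and put $b_p=\phi_pb_{p_0}\phi_p^{-1}$. These elements commute, and $\bar
gb_p\bar g^{-1}=b_{gp}$. Therefore
$$
g\longmapsto\bar g\prod_{p\in\pp}b_p^{\kappa(g,p)}
$$
is a homomorphism $G\to F$. Suppose that $g$ is in its kernel. Then $\bar g$
preserves every $J(p)$ and is the identity outside their union. It is also the
identity on each $J(p)$, as shown above. So $g\in N$ and all the exponents
$\kappa(g,p)$ vanish. Hence $g=1$.
\endproof

\begin{thebibliography}{99}

\bibitem{ADS} Y.\,Antol\'{\i}n, W.\,Dicks, Z.\,\v{S}uni\'c. Left relatively convex
subgroups. In: Topological Methods in Group Theory, London Math. Soc. Lecture
Note Ser. 451, Cambridge Univ. Press, 2018.

\bibitem{BG09} V.\,V.\,Bludov, A.\,M.\,W.\,Glass. Word problems, embeddings, and
free products of right-ordered groups with amalgamated subgroup. Proc. London
Math. Soc. 99 (2009), 585--608.

\bibitem{BG12} V.\,V.\,Bludov, A.\,M.\,W.\,Glass. A finitely presented orderable
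group with insoluble word problem. Bull. London Math. Soc. 44 (2012), 85--98.

\bibitem{BH} W.\,W.\,Boone, G.\,Higman. An algebraic characterization of groups
with soluble word problem. J. Austral. Math. Soc. 18 (1974), 41--53.

\bibitem{BuHa} R.\,G.\,Burns, V.\,W.\,D.\,Hale. A note on group rings of certain
torsion-free groups. Canad. Math. Bull. 15 (1972), 441--445.

\bibitem{CFP} J.\,W.\,Cannon, W.\,J.\,Floyd, W.\,R.\,Parry. Introductory notes on
Richard Thompson's groups. Enseign. Math. 42 (1996), 215--256.

\bibitem{Da} A.\,Darbinyan. Computability, orders, and solvable groups. J. Symb.
Logic 85 (2020), 1588--1598.

\bibitem{DS} A.\,Darbinyan, M.\,Steenbock. Embeddings into left-orderable simple
groups. arXiv:2005.06183.

\bibitem{DK} G.\,Duchamp, D.\,Krob. The lower central series of the free partially
commutative group. Semigroup Forum 45 (1992), 385--394.

\bibitem{Ge} A.\,Genevois. An introduction to diagram groups. arXiv:2211.12068.

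\bibitem{GS2} V.\,S.\,Guba, M.\,V.\,Sapir. Diagram groups and directed
$2$-complexes: homotopy and homology. J. Pure Appl. Algebra 205 (2006), 1--47.

\bibitem{GS} V.\,S.\,Guba, M.\,V.\,Sapir. Diagram groups are totally orderable.
J. Pure Appl. Algebra 205 (2006), 48--73; arXiv:math/0305153.

\bibitem{HW} F.\,Haglund, D.\,T.\,Wise. Special cube complexes. Geom. Funct. Anal.
17 (2008), 1551--1620.

\bibitem{Hall} P.\,Hall. Wreath powers and characteristically simple groups.
Proc. Cambridge Philos. Soc. 58 (1962), 170--184.

\bibitem{Hig} G.\,Higman. Subgroups of finitely presented groups. Proc. Roy. Soc.
Ser. A 262 (1961), 455--475.

\bibitem{HL} J.\,Hyde, Y.\,Lodha. Finitely presented simple left-orderable groups
in the landscape of Richard Thompson's groups. Preprint, 2023.

\bibitem{LS} R.\,C.\,Lyndon, P.\,E.\,Schupp. Combinatorial Group Theory. Springer,
1977.

\bibitem{Ne} B.\,H.\,Neumann. Embedding theorems for ordered groups. J. London
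Math. Soc. 35 (1960), 503--512.

\bibitem{OS} A.\,Yu.\,Olshanskii, M.\,V.\,Sapir. Length and area functions on
groups and quasi-isometric Higman embeddings. Internat. J. Algebra Comput. 11
(2001), 137--170.

\bibitem{OAI} OpenAI. Finite algebraic envelopes and the Boone--Higman conjecture.
Preprint, September 2026, github.com/openai/math.

\bibitem{Rips} E.\,Rips. Subgroups of small cancellation groups. Bull. London
Math. Soc. 14 (1982), 45--47.

\bibitem{Ro} H.\,Rogers, Jr. Theory of Recursive Functions and Effective
Computability. McGraw-Hill, 1967.

\bibitem{Se} H.\,Servatius. Automorphisms of graph groups. J. Algebra 126 (1989),
34--60.

\end{thebibliography}

\end{document}
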